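\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\DR}{DR}

\title[Galois symmetry of periodic pencils]{Galois symmetry of periodic pencils and quantum connections of symplectic resolutions}
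\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the monodromy of pencils of flat connections that admit shift operators. For every such pencil we prove that the semisimplified monodromy at rational parameters is arithmetic, and that its character is determined by the first-order terms of the monodromy and is defined over the field they generate. On a punctured line, the Taylor coefficients of the character are morphisms of mixed Tate motives. We show that the equivariant quantum connection of an arbitrary conical symplectic resolution is a pencil of this kind, and deduce that the characteristic polynomials of its monodromy have coefficients in $\Z[\frac12][v^{\pm1}]$. The main tool is a countability theorem for families that are algebraic on both sides of the Riemann--Hilbert correspondence.
\end{abstract}

\maketitle

\section{Background and Results}

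\subsection{Context}
The equivariant quantum connection of a conical symplectic resolution comes with shift operators, which identify the connections at equivariant parameters differing by an integer \cite{BMO,Iri17}. Lee \cite{Lee} used this symmetry to identify quantum Steenrod operations with the $p$-curvature of the connection. Etingof and Varchenko \cite{EV1,EV2} isolated the underlying structure under the name \emph{periodic pencil}. They proved that a periodic pencil has regular singularities, and has nilpotent $p$-curvature at rational parameters. The Andr\'e--Bombieri--Dwork conjecture then predicts that its composition factors come from geometry.

The monodromy of a connection of geometric origin is very special. Its traces are algebraic integers, and the associated $\ell$-adic local system is \emph{arithmetic}: its isomorphism class has a finite orbit under the Galois group of the ground field. For symplectic resolutions, Bezrukavnikov and Okounkov predict that the monodromy is induced by derived equivalences acting on equivariant $K$-theory \cite{Oko}, so that it should be defined over a ring of integral Laurent polynomials.

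Such properties are usually proved one example at a time, through integral representations, quantum groups or stable envelopes. In this paper we derive them from the existence of the shift operator alone.

\subsection{Main results}
Let $U$ be a smooth connected quasi-projective complex variety with fundamental group $\pi$, and let $V$ be a vector space of dimension $r$. A \emph{pencil} is a family of flat connections
\[
\nabla(s)=d-sB,\qquad B\in\Omega^1(U)\otimes\End V .
\]
It is \emph{periodic} if $\nabla(s)$ and $\nabla(s+1)$ are isomorphic as algebraic connections over $\C(s)$. An isomorphism is called a shift operator.

Let $\rho_s$ be the monodromy of a periodic pencil. For $\gamma\in\pi$, the function $\tr\rho_s(\gamma)$ is entire, $1$-periodic and of exponential type. Hence
\[
\tr\rho_s(\gamma)=\chi(\gamma)(e^{2\pi is})\quad\text{for some}\quad \chi(\gamma)\in\C[v^{\pm1}] .
\]
We call $\chi$ the \emph{character} of the pencil. To first order,
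\[
\rho_s(\gamma)=1+2\pi is\,R_\gamma+O(s^2),\qquad R_\gamma=\frac1{2\pi i}\int_\gamma B .
\]
On an open subset of affine space, the $R_\gamma$ are integer combinations of the residues of $B$. Let $E\subset\C$ be the field generated by the numbers
\begin{equation}\label{eq:words}
\tr(R_{\gamma_1}\cdots R_{\gamma_j}),\qquad j\ge0,\quad\gamma_1,\dots,\gamma_j\in\pi .
\end{equation}

Choose a finitely generated field $k\subset\C$ over which $U$ and its base point are defined. Its Galois group $G_k$ acts on the profinite completion $\widehat\pi$. Let $\kappa\colon G_k\to\widehat\Z^\times$ be the cyclotomic character.

\begin{thm}\label{thm:A}
Let $\nabla$ be a periodic pencil on $U$.
\begin{enumerate}[label=(\roman*)]
\item $E$ is a number field, and $\chi(\gamma)\in E[v^{\pm1}]$ for all $\gamma\in\pi$.
\item For almost all primes $\ell$ and every embedding $\Qb\to\Qb_\ell$, the following holds. For each root of unity $\zeta$ the function $\gamma\mapsto\chi(\gamma)(\zeta)$ extends continuously to $\widehat\pi$, and there is an open subgroup $G\subset G_k$, independent of $\zeta$, such that
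\begin{equation}\label{eq:galois}
\chi(g\gamma)(\zeta)=\chi(\gamma)(\zeta^{\kappa(g)})\qquad(g\in G,\ \gamma\in\widehat\pi).
\end{equation}
In particular, the semisimplification of $\rho_s$ is arithmetic for every $s\in\Q$.
\item Two periodic pencils on $U$ with the same numbers \eqref{eq:words} have the same character.
\end{enumerate}
\end{thm}

On a rational base the Galois symmetry is motivic. Let $I$ be the augmentation ideal of the group ring of $\pi$, and expand
\[
\chi(\gamma)(e^y)=\sum_{j\ge0}\chi_j(\gamma)\,y^j .
\]
The function $\chi_j$ factors through $\Q[\pi]/I^{j+1}$. If $U$ is the complement of finitely many $k$-points in the line over a number field $k$, this space is the Betti realization of a mixed Tate motive $\mathsf A_j$ over $k$ \cite{DG}.

\begin{thm}\label{thm:B}
Let $\nabla$ be a periodic pencil on an open subset $U\subset\A^m$ defined over $\Qb$.
\begin{enumerate}[label=(\roman*)]
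\item If $m=1$, each $\chi_j$ is the Betti realization of a morphism of motives $\mathsf A_j\to E\otimes_\Q\Q(j)$.
\item For every $\gamma\in\pi$, the characteristic polynomial of $\rho_s(\gamma)$ has coefficients in $\cO_E[\frac12][v^{\pm1}]$, where $v=e^{2\pi is}$.
\end{enumerate}
\end{thm}

Now let $X\to X_0$ be a conical symplectic resolution. Thus $X$ is a smooth symplectic variety, projective and birational over the normal affine variety $X_0$, and $\Gm$ acts so as to contract $X_0$ to a point and scale the symplectic form with positive weight. Let $h$ be the equivariant parameter. Choose a basis $b_1,\dots,b_m$ of $H^2(X;\Z)/\text{torsion}$ consisting of ample classes, with integral equivariant lifts, and let $q_1,\dots,q_m$ be the corresponding Novikov variables. Put
\[
V=H^*_{\Gm}(X;\Q)/(h-1),\qquad B=\sum_i(b_i\,*)\,\frac{dq_i}{q_i}.
\]
Since $c_1(X)=0$, conjugation by the grading identifies the quantum connection $tq_i\partial_{q_i}+b_i*$ with the pencil $d-sB$ at $s=-h/t$. A priori $B$ is only a formal series in $q$.

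\begin{thm}\label{thm:C}
For every conical symplectic resolution, $B$ is a finite sum $\sum_jR_j\,d\log f_j$ with $R_j\in\End_\Q V$ and $f_j\in\Qb[q_1,\dots,q_m]$, and the pencil $d-sB$ is periodic. Hence Theorems \ref{thm:A} and \ref{thm:B} apply with $E=\Q$. In particular, the characteristic polynomials of the monodromy have coefficients in $\Z[\frac12][v^{\pm1}]$, and the semisimplified monodromy at rational $s$ is arithmetic.
\end{thm}

No Hamiltonian torus action is assumed, and there is no condition on fixed points.

\begin{rem}
Etingof and Varchenko allow several parameters $s_1,\dots,s_n$. The restriction of such a pencil to a line spanned by an integer vector is a periodic pencil in our sense. These lines contain all rational points, and the restriction to a suitable line separates the coefficients of any given Laurent polynomial. So the statements about coefficients and arithmeticity hold for any number of parameters.
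\end{rem}

\begin{rem}
The results fall short of the conjectures above in three ways. They concern only the semisimplification of the monodromy. They do not give geometric origin, although the relative Fontaine--Mazur conjecture would deduce it from arithmeticity \cite{Pet}. Finally, they do not identify the monodromy of a symplectic resolution with a categorical action. The prime $2$ is inverted only because we use de Jong's conjecture in the range proved in \cite{Gai}.
\end{rem}

\subsection{Methods}
A periodic pencil is algebraic in $s$ as a family of connections, and algebraic in $v=e^{2\pi is}$ as a family of representations. We show that, on a given curve, the families of this kind passing through a unipotent connection have only countably many characters. Near a unipotent connection the Riemann--Hilbert map is polynomial to each order in $s$. A continuous supply of such families would therefore give an algebraic family of connections with algebraic, nonconstant traces, and a WKB estimate rules this out.

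The Galois group acts on local systems, but it does not obviously preserve the class of pencils. To handle this, we use the shift operator to write the monodromy as the fibrewise Mellin transform of a constructible complex on $U\times\Gm$. Galois conjugates of that complex can be transformed back, and they give families of the same countable class. A countable orbit of a profinite group is finite, which proves Theorem \ref{thm:A}(ii). The remaining statements about pencils follow from weights, Soul\'e's theorem on regulators, and de Jong's conjecture.

For Theorem \ref{thm:C}, we realize a deformation of $X$ as a fixed component of a $\Gm$-action on a larger variety. The quantum connection and shift operator of that variety are polynomial in the new equivariant parameter. This forces those of $X$ to be rational in $q$.

\subsection{Related work}
The closest earlier results are in \cite{EV1,EV2}. There the monodromy of a periodic pencil is shown to be defined over a finite extension of $\C(v)$, and algebraicity of its de Rham and Betti realizations is studied under the name \emph{quasi-geometric}. We claim no novelty for algebraicity by itself. Those papers treat symplectic resolutions with finitely many torus fixed points, and they leave rationality in $q$ as a hypothesis. For Springer resolutions and many quiver varieties the connection and its monodromy are known far more explicitly; see \cite{BMO,Oko} and the recent \cite{WC}. For later work on Lee's $p$-curvature conjecture see \cite{PC,Sei}.

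Bi-algebraic subvarieties for the Riemann--Hilbert correspondence go back to Simpson \cite{Sim93}; see also \cite{BBT,PT}. Deducing arithmeticity from rigidity is another of his ideas \cite{Sim92}, and integrality of cohomologically rigid local systems is due to Esnault and Groechenig \cite{EG}. The members of a pencil need not be rigid, and we use rigidity of the whole family instead. The Mellin transform is that of \cite{LS,GL}. Our use of weights on the unipotent completion follows Litt \cite{Lit}, and the application of de Jong's conjecture to complex local systems originates with Drinfeld \cite{Dri}. Section \ref{sec:sr} borrows the use of an auxiliary $\Gm$-variety from Iritani's work on blowups \cite{Iri23}.

\subsection{Organization of the paper}
Section \ref{sec:bialg} proves the countability theorem. Section \ref{sec:mellin} treats the Mellin transform. Section \ref{sec:galois} proves Theorems \ref{thm:A} and \ref{thm:B}, and Section \ref{sec:sr} proves Theorem \ref{thm:C}.

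\section{Bi-algebraic families of connections}\label{sec:bialg}
In this section and the next, $U$ is a smooth connected affine curve with compactification $\overline U$. The main result of this section is Theorem \ref{thm:countable}.

\subsection{Conventions}
A \emph{family} over a smooth connected affine curve $C$ is an algebraic vector bundle on $U\times C$ with a connection along $U$. The double dual of a coherent sheaf with such a connection is a family, because $U\times C$ is a smooth surface. In particular, every subquotient of the generic fibre of a family extends to a family.

A point of $C$ is \emph{very general} if it is not algebraic over a countable field of definition of the data at hand. The fibre at such a point is obtained from the geometric generic fibre by an isomorphism of fields. We call a family \emph{regular} if its generic fibre has regular singularities. A logarithmic lattice then extends to a vector bundle on $\overline U\times C$, so every fibre has regular singularities.

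\subsection{Families with algebraic traces}

\begin{prop}\label{prop:key}
Let $\cM$ be a regular family over $C$, with monodromy $\rho_c$ at $c\in C$. Suppose that $c\mapsto\tr\rho_c(\gamma)$ is a regular function on $C$ for every $\gamma\in\pi$. Then these functions are constant.
\end{prop}

\begin{proof}
We may replace $C$ by an open subset of a finite cover. The eigenvalues of $\rho_c(\gamma)$ are algebraic functions of $c$. So the traces on any subquotient family are holomorphic of moderate growth, hence regular. We may therefore assume that the generic fibre is absolutely irreducible, of rank $r$. The eigenvalues $\alpha$ of the residues of a logarithmic lattice are algebraic functions of $c$. They are constant, since $e^{2\pi i\alpha}$ is algebraic as well.

Fix a point at infinity of $C$, with local parameter $1/\xi$. It suffices to show that the traces stay bounded as $\xi\to+\infty$. Choose a section of $\cM^\vee$ that is a cyclic vector on the generic fibre. Pairing it with flat sections gives an $r$-dimensional space $\mathcal S_\xi$ of holomorphic functions on the universal cover $\widetilde U$. These are the solutions of an equation
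\begin{equation}\label{eq:ode}
y^{(r)}+a_1y^{(r-1)}+\dots+a_ry=0,\qquad a_j\in\C(U\times C),
\end{equation}
where derivatives are taken with respect to a nonconstant function $z$ on $U$. Write $\|y\|_K=\sup_K|y|$. Below $\xi$ is large, and $N$ denotes constants independent of $\xi$ and of $y\in\mathcal S_\xi$.

\emph{Step 1.} We claim that for any two closed discs $D,D'\subset\widetilde U$,
\begin{equation}\label{eq:doubling}
\|y\|_{D'}\le\xi^N\|y\|_D .
\end{equation}
The monodromy of a very general fibre is irreducible. By Burnside's theorem there are $\gamma_1,\dots,\gamma_{r^2}\in\pi$ whose actions form a basis of the endomorphisms of its solution space. Their Gram determinant for the trace form is then a nonzero regular function on $C$. Hence, for each $\gamma\in\pi$, we have $y\circ\gamma=\sum_ic_i(\xi)\,y\circ\gamma_i$ with $c_i$ of polynomial growth.

Let $U_0$ be the complement of small open discs around the punctures. Choose a compact set $K_0\subset\widetilde U$ whose interior maps onto a neighbourhood of $U_0$, and put $K_1=\bigcup_i\gamma_iK_0$. We obtain
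\begin{equation}\label{eq:K}
\|y\|_K\le\xi^N\|y\|_{K_1}
\end{equation}
for each compact $K$ lying over $U_0$.

In the disc around a puncture, with coordinate $w$, a branch of $y$ has the form $\sum_{\alpha,j}w^\alpha(\log w)^jf_{\alpha j}(w)$. Here $j<r$, the $\alpha$ run through a fixed finite set of numbers that are distinct modulo $\Z$, and the $f_{\alpha j}$ are holomorphic on the whole disc. Each $f_{\alpha j}$ is a linear combination of finitely many branches of $y$, with coefficients independent of $\xi$. The maximum principle for the $f_{\alpha j}$ therefore extends \eqref{eq:K} to every compact $K\subset\widetilde U$.

By the two-constants theorem, there are a compact $K$ and $\theta\in(0,1]$ with $\|y\|_{K_1}\le\|y\|_D^\theta\|y\|_K^{1-\theta}$. With \eqref{eq:K} this gives $\|y\|_{K_1}\le\xi^N\|y\|_D$, and \eqref{eq:doubling} follows.

\emph{Step 2.} Let $d_j$ be the order of the pole of $a_j$ along $\xi=\infty$, and let $\mu=\max_jd_j/j$. We claim that $\mu\le0$.

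Suppose that $\mu>0$. Near a general point $z_0$, the vector $\mathbf y=(\xi^{-j\mu}y^{(j)})_{0\le j<r}$ satisfies $\mathbf y'=\xi^\mu(A(z)+o(1))\mathbf y$, where the companion matrix $A(z_0)$ is not nilpotent. After rotating the coordinate $z$, some eigenvalue of $A(z_0)$ has real part $a>0$. Choose $b\in(0,a)$ that is not the real part of an eigenvalue. By Lyapunov's lemma there is a Hermitian form $H$, possibly indefinite, such that
\[
\operatorname{Re}H\big((A(z_0)-b)u,u\big)\ge|u|^2\quad\text{for all }u .
\]
It is positive on an eigenvector for the chosen eigenvalue. Take this eigenvector as $\mathbf y(z_0)$. On a short horizontal segment from $z_0$ to a fixed point $z_1$, the derivative of $H(\mathbf y,\mathbf y)$ is at least $2b\xi^\mu H(\mathbf y,\mathbf y)$. Thus $|\mathbf y(z_1)|\ge e^{\delta\xi^\mu}$ for some $\delta>0$.

If $D$ is a sufficiently small fixed disc around $z_0$, Gronwall's inequality gives $\|y\|_D\le e^{\delta\xi^\mu/2}$. If $D'$ is a disc around $z_1$, Cauchy's estimates bound $|\mathbf y(z_1)|$ by a constant times $\|y\|_{D'}$. This contradicts \eqref{eq:doubling}.

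So $\mu\le0$, and the coefficients of \eqref{eq:ode} converge locally uniformly outside a finite subset of $U$. Every conjugacy class in $\pi$ is represented by a loop avoiding that subset. Hence the traces are bounded.
\end{proof}

\subsection{Countability}

\begin{defn}
A function $\chi\colon\pi\to\C[v^{\pm1}]$ is \emph{admissible} if there is a regular family
\[
d-(B_0+sB_1+\dots+s^eB_e),\qquad B_j\in\Omega^1(U)\otimes\operatorname{Mat}_r(\C),
\]
with $B_0$ strictly upper triangular, whose monodromy has traces $\chi(\gamma)(e^{2\pi is})$.
\end{defn}

\begin{thm}\label{thm:countable}
There are only countably many admissible functions on $\pi$.
\end{thm}

\begin{proof}
Define $U$ over a countable field $k$. Let $k_0\subset\C$ be the algebraic closure of the field generated by $k$, by $2\pi i$, and by all iterated integrals of forms in $\Omega^1(U_k)$ along elements of $\pi$. This field is countable.

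Fix $r$, and choose $\gamma_1,\dots,\gamma_n\in\pi$ such that, on representations of rank $r$, every trace is a polynomial in their traces. It suffices to show that the coefficients of the $\chi(\gamma_i)$ lie in $k_0$.

Let $A\subset\C$ be the $k_0$-algebra generated by these coefficients and by the coordinates of the entries of the $B_j$ in a $k$-basis of $\Omega^1(U_k)$. It is finitely generated. Since $B_0$ is strictly upper triangular, each Taylor coefficient of the monodromy at $s=0$ is a finite sum of iterated integrals. It is therefore a polynomial over $k_0$ in those coordinates. So the equality $\tr\rho_s(\gamma_i)=\chi(\gamma_i)(e^{2\pi is})$ amounts to a sequence of identities in $A$.

Consequently each point of the irreducible variety $T=\operatorname{Spec}(A\otimes_{k_0}\C)$ gives a family for which the same equality holds. The family at the generic point is regular, so the same is true on a dense open subset of $T$. Apply Proposition \ref{prop:key}, for each fixed $s$, to the curves in this subset. It shows that the coefficients of $\chi(\gamma_i)$ are constant on $T$. Hence they lie in $k_0$.
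\end{proof}

\section{Shift operators and the Mellin transform}\label{sec:mellin}
We now introduce a class of characters that is defined topologically, and so is stable under Galois conjugation. We show that it lies between the characters of periodic pencils and the admissible functions.

\subsection{Mellin characters}
Let $x$ be the coordinate on $\Gm$, and let $\cL_v$ be the rank one local system on $\Gm$ with monodromy $v$. Let $\Sigma\subset U\times\Gm$ be a closed subvariety that is finite \'etale over $U$. Let $Z$ be either $\Sigma$ or its complement. The projection $p\colon Z\to U$ is a topological fibre bundle. For a local system $\cV$ on $Z$, put
\[
\chi_\cV(\gamma)(v)=\sum_i(-1)^i\tr\big(\gamma\mid R^ip_*(\cV\otimes\cL_v)\big).
\]
By the Hopf trace formula on a finite cell model of the fibre, this is an integer combination of terms $\tr(\delta\mid\cV)v^{n}$. The loops $\delta$, the exponents $n$ and the coefficients do not depend on $\cV$. In particular $\chi_\cV(\gamma)$ is a Laurent polynomial, and its formation commutes with any change of the coefficient ring of $\cV$.

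Recall that a \emph{pseudocharacter} of rank $r$ is a class function taking the value $r$ at the identity and satisfying the Frobenius trace identity for $r\times r$ matrices. Over an algebraically closed field of characteristic zero, these are exactly the characters of representations of rank $r$ \cite{Tay}.

\begin{defn}
A \emph{Mellin character} is an integer combination of functions $\chi_\cV$, for various $\Sigma$, $Z$ and $\cV$. It is \emph{based} if it is a pseudocharacter of some rank $r$ and $\chi(\gamma)(1)=r$ for all $\gamma$.
\end{defn}

\begin{prop}\label{prop:mellin-adm}
A based Mellin character is admissible.
\end{prop}

\begin{proof}
Give each $\cV$ its regular algebraic connection, and twist it by $d-s\,dx/x$. If $Z=\Sigma$, take the direct image to $U\times\A^1$. Otherwise, take Deligne's logarithmic extension to $U\times\mathbb P^1$ and the higher direct images of its relative logarithmic de Rham complex. We obtain coherent sheaves on $U\times\A^1$ with Gauss--Manin connections along $U$. By Deligne's comparison and regularity theorems \cite[II.6, II.7]{Del}, their fibres at very general $s$ are regular and have local systems $R^ip_*(\cV\otimes\cL_{e^{2\pi is}})$.

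So there are regular families $\cM_+$ and $\cM_-$ over $\A^1$ whose characters differ by $\chi(\cdot)(e^{2\pi is})$ at very general $s$. Semisimplify their generic fibres and cancel the common factors. The very general fibres then have no factor in common either. Since $\chi(\cdot)(e^{2\pi is})$ is a true character, nothing remains of $\cM_-$. We are left with a regular family $\cM$ whose character is $\chi(\cdot)(e^{2\pi is})$, for all $s$ by continuity.

The fibre $\cM(0)$ is regular with unipotent monodromy. So it is an iterated extension of trivial connections, and it has a basis in which the connection matrix is strictly upper triangular. Finitely generated projective modules over $\cO(U)[s]$ are extended from the Dedekind ring $\cO(U)$. This basis therefore lifts to a basis of $\cM$.
\end{proof}

\subsection{Periodic pencils as Mellin transforms}
We use the Perron--Kreuser theorem \cite{Kre} in the following form. Consider a difference system $w(s+1)=S(s)w(s)$ with $S\in GL_n(\C(s))$, and let $d\in\Q$ be the smallest slope of its Newton polygon at infinity. For very general $a$, the solutions on $a+\mathbb N$ satisfying
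\begin{equation}\label{eq:recessive}
\log|w(a+j)|\le d\,j\log j+O(j)
\end{equation}
form a space whose dimension is the multiplicity of $d$.

\begin{prop}\label{prop:pencil-mellin}
Let $\nabla$ be a periodic pencil on $U$. After shrinking $U$ and replacing $B$ by a positive integer multiple, its character is a based Mellin character.
\end{prop}

\begin{proof}
The character is a pseudocharacter with value $r$ at $v=1$, so we need only show that it is a Mellin character. The pencil is regular by \cite[\S3.4]{EV2}. The shift permutes the composition factors of $\nabla$ over $\C(s)$. After rescaling $B$, each factor is itself periodic. It suffices to treat one factor $\cM$, with shift operator $S(s)\colon\cM(s)\to\cM(s+1)$.

\emph{Step 1: $\cM$ is absolutely irreducible.} By Tsen's theorem, the division algebra $\End\cM$ is a finite field extension of $\C(s)$. Conjugation by $S$ extends the automorphism $s\mapsto s+1$ to this field. Its finite set of branch points in $\A^1$ is then invariant under translation, hence empty. So $\End\cM=\C(s)$.

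\emph{Step 2: $S$ has a single slope.} Let $d$ be the smallest slope of $S$ over $\C(U)$, and let $a$ be very general. For $z\in U$, let $F_z\subset\cM(a)_z$ be the space of initial values of solutions of $w(s+1)=S(z,s)w(s)$ satisfying \eqref{eq:recessive}.

Since $\nabla$ is linear in $s$, parallel transport for $\nabla(a+j)$ along a fixed path has norm $e^{O(j)}$. The same holds on the subquotient $\cM(a+j)$, because bases depending rationally on $s$ distort norms only polynomially. As $S$ is flat, the spaces $F_z$ form a local subsystem of $\cM(a)$. It is nonzero by the Perron--Kreuser theorem at a very general $z$. By Step 1 and regularity, it is all of $\cM(a)$. So $d$ is the only slope.

Rescale $B$ again so that $d$ becomes an integer, and multiply $S$ by $s^{-d}$. Now all slopes are zero.

\emph{Step 3: a holonomic module.} Let $x$ and $x\partial_x$ act on sections of $\cM$ over $\C(s)$ by
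\[
(xm)(s)=S(s-1)\,m(s-1),\qquad x\partial_x\,m=s\,m .
\]
Together with the connection, this defines a $D$-module on $U\times\Gm$. Extend $\cM$ to a family $\cM^\circ$ over $\A^1$, and let $\cN=\sum_{e\in\Z}x^e\cM^\circ$ be the $D$-submodule it generates. Choose $0\ne g\in\C[s]$ with $x^{\pm1}\cM^\circ\subset g^{-1}\cM^\circ$.

Shrink $U$ so that it is finite \'etale over $\operatorname{Spec}\C[z,f^{-1}]$. Then $\cM^\circ$ is free over $\C[z,f^{-1},s]$. Apply at most $j$ of the operators $z,f^{-1},\partial_z,x^{\pm1},s$ to a basis vector, and move the powers of $x$ to the right. The coordinates of the result have denominator $f^{cj}\prod_{|i|\le j}g(s+i)$, for a fixed $c$, and numerator of degree $O(j)$. These elements span a space of dimension $O(j^2)$. So $\cN$ is holonomic by Bernstein's criterion.

Each $m\in\cN$ satisfies a minimal relation $\sum_{j=0}^ea_j(s)x^jm=0$ with $a_j\in\C(U)[s]$. Since all slopes vanish, $\deg a_0=\deg a_e\ge\deg a_j$. Read as a differential equation in $x$, the relation satisfies Fuchs' condition at $0$ and $\infty$. Thus $\cN$ is regular along $x=0$ and $x=\infty$. We do not need regularity elsewhere.

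\emph{Step 4: the de Rham complex.} By Kashiwara's theorem, $\mathcal F=\DR\cN$ is constructible; see \cite{HTT} for this and the other facts about $D$-modules that we use. Shrink $U$ so that the singular locus is contained in a subvariety $\Sigma$ that is finite \'etale over $U$. Write $i$ and $j$ for the inclusions of $\Sigma$ and its complement. We may assume that the cohomology sheaves of $i^!\mathcal F$ and $j^*\mathcal F$ are local systems.

The direct image to $U$ of $\cN$ twisted by $d-a\,dx/x$ is the cone of $s-a\colon\cN\to\cN$. If $a$ is not congruent modulo $\Z$ to a root of $g$, this cone is $\cM(a)$. The functor $\DR$ commutes with the direct image to $U\times\mathbb P^1$ by regularity along $x=0,\infty$. It commutes with the further direct image to $U$ by properness. Hence
\[
\DR\cM(a)\cong Rp_*(\mathcal F\otimes\cL_{e^{2\pi ia}}).
\]
The triangle $i_*i^!\mathcal F\to\mathcal F\to Rj_*j^*\mathcal F$ now writes the character of $\cM$ as an integer combination of functions $\chi_\cV$.
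\end{proof}

\section{Galois action on the monodromy}\label{sec:galois}
In this section we combine the results above to prove Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Galois equivariance}
We continue to assume that $U$ is an affine curve.

\begin{prop}\label{prop:galois}
A based Mellin character $\chi$ has coefficients in $\cO_F[1/N]$, for some number field $F$ and integer $N$. It satisfies the conclusion of Theorem \ref{thm:A}(ii).
\end{prop}

\begin{proof}
By Proposition \ref{prop:mellin-adm} and Theorem \ref{thm:countable}, the set of based Mellin characters is countable. It is stable under the automorphisms of $\C$ acting on coefficients. So the coefficients of $\chi$ are algebraic.

The finitely many local systems $\cV$ occurring in $\chi$ are defined over a finitely generated $\Qb$-algebra. Specializing at a $\Qb$-point does not change $\chi$. We may therefore assume that they are defined over a ring $\cO_F[1/N]$.

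Fix $\ell\nmid N$ and an embedding $\Qb\to\Qb_\ell$, and extend it to an isomorphism $\C\cong\Qb_\ell$. Enlarge $k$ so that all the $\Sigma$ are defined over it; this replaces $G_k$ by a group with open image in it. Each $\cV$ is now a lisse $\ell$-adic sheaf on $Z_{\overline k}$. For a root of unity $\zeta$, Artin's comparison theorem shows that $\chi(\cdot)(\zeta)$ is a virtual character of lisse sheaves on $U_{\overline k}$. So it extends to a continuous pseudocharacter of $\widehat\pi$.

For $g\in G_k$, let $\chi^g$ be the Mellin character obtained by replacing each $\cV$ with its conjugate $g^*\cV$. Since $g^*\cL_\zeta\cong\cL_{\zeta^{\kappa(g)}}$, transport of structure gives
\[
\chi^g(\gamma)(\zeta^{\kappa(g)})=\chi(g\gamma)(\zeta).
\]
Thus $\chi^g$ takes the value $r$ at $v=1$. It satisfies the pseudocharacter identities at all roots of unity, hence identically. So $\chi^g$ is based.

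The formula also shows that $\chi^g$ depends only on $\chi$ and $g$, and that $g\mapsto\chi^g$ is the orbit map of a group action. The stabilizer is the set of $g$ satisfying \eqref{eq:galois}, which is closed. It has countable index, so it is open by Baire's theorem.
\end{proof}

\begin{lem}\label{lem:weights}
Let $\chi$ be a based Mellin character such that $\chi(I^j)\subset(v-1)^j\C[v^{\pm1}]$ for all $j$.
\begin{enumerate}[label=(\roman*)]
\item For almost all $\ell$ and all $g$ in an open subgroup of $G_k$,
\begin{equation}\label{eq:formal}
\chi_j\circ g=\kappa(g)^j\chi_j\quad\text{on }\Q_\ell[\pi]/I^{j+1},\text{ for all }j.
\end{equation}
\item Among such characters, $\chi$ is determined by the restrictions $\chi_j|_{I^j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cO$ be the ring of integers of the completion of $F$. Modulo $(v-1)^j$, the function $\chi$ factors through $\Z[\pi]/I^j$. So it extends to a continuous map $\widehat\pi\to\cO[\![v-1]\!]$. By \eqref{eq:galois}, the series $\chi(g\gamma)(v)-\chi(\gamma)(v^{\kappa(g)})$ vanishes at all roots of unity of $\ell$-power order. It is therefore zero by Weierstrass preparation. Putting $v=e^y$ gives (i).

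Let $\chi'$ be a second such character with the same restrictions. Choose $g$ satisfying \eqref{eq:formal} for both characters, and which is a power of a Frobenius element at a closed point of a smooth model of $k$. Then $\kappa(g)$ is, $\ell$-adically, an integer $q>1$. By Weil's theorem for curves, the eigenvalues of $g$ on $H_1(U;\Q_\ell)$ have complex absolute value $q^{1/2}$ or $q$. Its eigenvalues on $\Q_\ell[\pi]/I^j$ thus have absolute value at most $q^{j-1}$. But $\chi_j-\chi_j'$ is a functional on this space on which $g$ acts by $q^j$. So it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By the Lefschetz theorem, $U$ contains an affine curve whose fundamental group surjects onto $\pi$. After enlarging $k$, the surjection is Galois equivariant. The theorem for the curve, or for an open subset of it, thus implies the theorem for $U$. The choice of base point is immaterial because $\chi$ is a class function.

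Replacing $B$ by $nB$ leaves $E$ unchanged and replaces $\chi(\gamma)(v)$ by $\chi(\gamma)(v^n)$, so it is also harmless. By Proposition \ref{prop:pencil-mellin}, we may assume that $\chi$ is a based Mellin character. Part (ii) is then Proposition \ref{prop:galois}.

Since $\rho_0$ is trivial, Lemma \ref{lem:weights} applies, and
\[
\chi_j\big((\gamma_1-1)\cdots(\gamma_j-1)\big)=\tr(R_{\gamma_1}\cdots R_{\gamma_j}).
\]
This proves (iii). It also shows that $E\subset F$, so $E$ is a number field. If $\sigma$ is an automorphism of $\C$ fixing $E$, Lemma \ref{lem:weights}(ii) gives $\sigma\chi=\chi$. This proves (i).
\end{proof}

\subsection{Mixed Tate motives and integrality}

\begin{proof}[Proof of Theorem \ref{thm:B}(i)]
Let $\phi\colon E\to\Q$ be a linear map. The functional $\phi\circ\chi_j$ is a linear combination of the conjugates of $\chi_j$. So it satisfies \eqref{eq:formal} for some odd $\ell$ and some open subgroup $G\subset G_k$. It is thus a $G$-invariant vector in the rational Betti realization of $\mathsf M=\mathsf A_j^\vee(j)$, a motive of weights $\le0$.

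Its image in $\operatorname{gr}^W_0\mathsf M$ defines a morphism $\Q(0)\to\operatorname{gr}_0^W\mathsf M$. Pulling back gives an extension of $\Q(0)$ by $W_{-1}\mathsf M$, and our vector splits its $\ell$-adic realization. For $n\ge1$ the map
\[
\operatorname{Ext}^1(\Q(0),\Q(n))=K_{2n-1}(k)\otimes\Q\longrightarrow H^1(G,\Q_\ell(n))
\]
is injective, by Kummer theory for $n=1$ and by Soul\'e's theorem \cite{Sou} for $n\ge2$. Also $\Q_\ell(n)$ has no $G$-invariants. By induction on the weight filtration, both statements hold with $W_{-1}\mathsf M$ in place of $\Q(n)$. So the extension splits as an extension of motives, and the unique splitting realizes to our vector.
\end{proof}

For part (ii) we use de Jong's conjecture \cite{dJ}, proved by Gaitsgory \cite{Gai} for odd $\ell$, in the following form. Consider a smooth curve over a finite field of characteristic different from $\ell$. Take a continuous absolutely irreducible representation of its geometric fundamental group over a finite extension of $\mathbb F_\ell(\!(z)\!)$. If its isomorphism class is fixed by a power of Frobenius, then it has finite image.

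\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
Restricting to a general line defined over $\Qb$, we may assume $m=1$. By part (i), the identity \eqref{eq:formal} now holds for \emph{every} prime $\ell$. Fix an odd $\ell$ and an embedding $E\to\Qb_\ell$.

Let $c(\gamma)$ denote any coefficient of the characteristic polynomial of $\rho_s(\gamma)$. It is a polynomial over $\Q$ in the $\chi(\gamma^n)$, so it lies in $E[v^{\pm1}]$. Its value at $v=1$ is an integer. Its Taylor coefficients at $v=1$ extend continuously to $\widehat\pi$, and $c(g\gamma)(v)=c(\gamma)(v^{\kappa(g)})$ as formal series. By Donkin's theorem \cite{Don}, finitely many of the functions $c(\gamma)$ generate the coordinate ring of the character scheme of the free group $\pi$ over $\Z$.

Suppose that one of these generators is not $\ell$-integral. Write the generators as $\sum_na_{i,n}(v-1)^n$. The $a_{i,n}$ are bounded and not all integral, so the minimum $\epsilon$ of $|a_{i,n}|^{-1/n}$ over $n\ge1$ is attained and is less than $1$. In a finite extension of $\Q_\ell$, with ring of integers $\cO$ and residue field $\mathbb F$, choose $\varpi$ with $|\varpi|=\epsilon$. Substitute $v=1+\varpi z$. Then every $c(\gamma)$ lies in $\cO[\![z]\!]$, and at least one reduction $\bar c(\gamma)\in\mathbb F[\![z]\!]$ is nonconstant.

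If $\kappa(g)\equiv1\bmod\ell$, then $((1+\varpi z)^{\kappa(g)}-1)/\varpi$ reduces to $z$. So $\bar c(g\gamma)=\bar c(\gamma)$ for all $g$ in an open subgroup of $G_k$.

The $\bar c$ are the coefficients of the characteristic polynomials of a representation $\bar\rho$ of $\pi$ over a finite extension of $\mathbb F(\!(z)\!)$, which we may take to be a sum of absolutely irreducible ones. Each summand has integral traces, so it preserves a lattice and extends continuously to $\widehat\pi$. Its reduction is unipotent, so it factors through the pro-$\ell$ quotient. By the Brauer--Nesbitt theorem, its isomorphism class is fixed by an open subgroup of $G_k$.

Specialize $U$ at a prime of good reduction not dividing $\ell$. This preserves the pro-$\ell$ geometric fundamental group and the action of Frobenius on it. By de Jong's conjecture, $\bar\rho$ has finite image. Then all $\bar c(\gamma)$ are constant, which is a contradiction.
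\end{proof}

\section{Quantum connections of symplectic resolutions}\label{sec:sr}
In this section we prove Theorem \ref{thm:C}. We first show that the quantum connection and the shift operator are rational in $q$, and then determine the polar behaviour of the connection. We use even cohomology with rational coefficients, graded by complex degree, and take curve classes modulo torsion. Put $n=\dim X$.

\subsection{An auxiliary variety}
Let $\cX\to\A^1$ be the twistor deformation of $X$ attached to an ample line bundle $L$; see \cite{Nam} and \cite[\S2]{BPW}. It is smooth and $\Gm$-equivariant, with central fibre $X$. The affinization $\cX\to\cX_0$ is projective and is an isomorphism away from the central fibre. The bundle $L$ extends to an equivariant relatively ample bundle.

Restriction identifies $H^*_{\Gm}(\cX)$ with $H^*_{\Gm}(X)$. It preserves the quantum product, because the virtual classes of $X$ are the Gysin pullbacks of those of $\cX$. Let $\cX^\circ$ be the locus where $\cX\to\cX_0$ is an isomorphism. Its complement has codimension at least two in $\cX$. We also use that $\dim X\times_{X_0}X=n$ \cite{Kal}.

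Let $\mathbb L$ be the total space of $L$. The torus $T=\Gm\times\Gm$ acts on it, the second factor by scaling the fibres, with equivariant parameter $\lambda$. Choose weight vectors in $H^0(\cX,L^{-1})$ generating $L^{-1}$ over $\cX^\circ$. They define a map $\mathbb L\to W_0=\cX_0\times\A^M$, which is a closed embedding over $\cX^\circ$. Change the linearization of $L$ so that the first factor of $T$ contracts $W_0$ to a point.

The pullback of $L$ to $\mathbb L$ is ample, so sections of one of its powers give an equivariant immersion $\mathbb L\to W_0\times\mathbb P^N$. Let $W$ be an equivariant projective resolution of the closure, obtained by blowups away from $\mathbb L$. It has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $W$ is projective over $W_0$, and no complete curve in $W$ lies over $\cX^\circ$.
\item The zero section $\iota\colon\cX\to W$ is a fixed component of the second $\Gm$, with normal bundle $L$.
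\item There is an ample class $\omega$ on $W$ with $\iota^*\omega=c\,c_1(L)=c\,\iota^*c_1(W)$ non-equivariantly, for some $c>0$.
\end{enumerate}
Lift $\omega$ equivariantly so that the second $\Gm$ has weight zero along $\cX$. Since the attracting set of $\cX$ is open, the weight of $\omega$ along every other fixed component of this group is nonzero.

The closure in $W\times_{\cX_0}\cX$ of the graph of $\mathbb L\to\cX$ is proper over $W$. As a correspondence it defines a map $\jmath\colon H_T^*(\cX)\to H_T^*(W)$ with $\iota^*\jmath=1$. In particular $H_2(X)$ embeds in $H_2(W)$. So the Novikov ring of $X$ embeds in the Novikov ring $\Lambda$ of $W$, whose monomials we write as $Q^\beta$.

Let $\Lambda_b\subset\Lambda$ be the subring of series on whose support $c_1(W)$ is bounded above, and let $K$ be its fraction field.

\begin{lem}\label{lem:rational}
A series $f$ in the Novikov variables of $X$ that lies in $K$ is a rational function of $q$.
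\end{lem}

\begin{proof}
Give $Q^\beta$ the weight $(\omega-c\,c_1(W))\cdot\beta$. An element of $\Lambda_b$ has only finitely many terms of each weight, and $f$ has weight zero by (c). Suppose that $gf=g'$ with $g,g'\in\Lambda_b$ and $g\ne0$. Take the terms in one coset of $H_2(X)$ on which $g$ is nonzero. This gives a relation $g_0f=g_0'$ with Laurent polynomials $g_0\ne0$ and $g_0'$ in $q$.
\end{proof}

\subsection{Localization}
For $Y=W$ or $Y=\cX$, consider the fundamental solution
\[
\Psi_Y\alpha=\alpha+\sum_{\beta\ne0}Q^\beta\,\mathrm{ev}_{1*}\Big(\frac{\mathrm{ev}_2^*\alpha}{t-\psi_1}\cap[\overline M_{0,2}(Y,\beta)]^{\mathrm{vir}}\Big).
\]
Its Novikov coefficients are rational functions of $t$ and the equivariant parameters. Let $\mathbb S_Y$ be the shift operator for the conical action. We use the following facts from \cite[Remark 3.10, Definition 3.13, Theorem 3.14]{Iri17}. The operator $\mathbb S_Y$ is homogeneous, is semilinear for $h\mapsto h-t$, and is defined without inverting the equivariant parameters. For a divisor class $D$,
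\begin{equation}\label{eq:intertwine}
\Psi_Y\circ(t\partial_D+D\,*)=(t\partial_D+D\,\cup)\circ\Psi_Y,\qquad \Psi_Y\circ\mathbb S_Y=\mathcal S_Y\circ\Psi_Y .
\end{equation}
Here $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$. On each fixed component, $\mathcal S_Y$ is the substitution $h\mapsto h-t$ followed by multiplication by a Novikov monomial and by finitely many factors $(\nu+jt)^{\pm1}$, where $\nu$ is an equivariant Chern root of the normal bundle. Up to a Novikov monomial, $\mathbb S_Y$ commutes with the quantum connection.

From now on put $\lambda=1$. Let $\bH$ and $\bH_W$ be the $h$-adic completions of the equivariant cohomology of $\cX$ and $W$. The operators $D\,*$ and $\mathbb S_W$ are homogeneous and polynomial in $(h,\lambda,t)$, with $\deg Q^\beta=c_1(W)\cdot\beta$. So their matrix entries lie in $\Lambda_b[\![h,t]\!]$.

We use two gradings on $\bH$, in both of which Novikov variables have degree zero. The \emph{cohomological} degree counts $h$ but not $t$, and the \emph{total} degree counts both. We write $O(j)$ for an operator that raises total degree by at least $j$. The total degree of a rational function of $(h,t)$ is understood as its order at the origin, which is invariant under the shift. The operator $\Psi_\cX$ is homogeneous of total degree zero.

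Define
\[
\Theta=\iota^*\Psi_W\,\jmath\colon\bH\to\bH,\qquad P=\Theta^{-1}\iota^*\Psi_W\colon\bH_W\to\bH .
\]

\begin{lem}\label{lem:theta}
The operator $P$ is a power series in $h$ and $t$, with $P\jmath=1$ and $P\equiv\iota^*\bmod h$. Moreover $\Theta=\Psi_\cX+O(1)$.
\end{lem}

\begin{proof}
We begin with three consequences of (a). They are checked on the expansion at $t=\infty$, and then hold for the rational functions of $t$.
\begin{enumerate}
\item The image of $\iota^*\Psi_W-\iota^*$ consists of classes supported on $X$. Such classes are divisible by $h$.
\item The coefficients of $\Theta-1$ are correspondences supported on $X\times_{X_0}X$, which has dimension $\dim\cX-1$. So $\Theta-1$ strictly raises cohomological degree.
\item The class $(\Theta-1)1$ is supported on $\cX\smallsetminus\cX^\circ$. So it has cohomological degree at least two.
\end{enumerate}

Let $\Psi^{\mathrm{tw}}(\tau)$ be the fundamental solution of the big quantum cohomology of $\cX$, twisted by $L$ and the inverse $T$-equivariant Euler class. Expanding in $\Q(\!(t)\!)[\![h]\!]$, we have a factorization
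\begin{equation}\label{eq:givental}
\iota^*\Psi_W=\Psi^{\mathrm{tw}}(\tau)\circ\mathsf R ,
\end{equation}
where $\mathsf R$ is a power series in $t$, and $\tau=0$ and $\mathsf R=\iota^*$ at $Q=0$.

This is Givental's localization argument; see \cite{Bro} and \cite[\S4]{Iri23}. Apply virtual localization for the second $\Gm$ to the restriction to $\cX$ of the big $J$-function of $W$. The terms in which the descendant marking lies on a moving component are regular at $t=0$, since $\psi_1$ has nonzero weight there. In the remaining terms the marking lies on a stable map to $\cX$. These add up to twisted invariants of $\cX$ whose insertions are the regular terms. So the restricted $J$-function lies on the twisted Lagrangian cone. Its derivatives lie in a tangent space of the cone, and every such space has the form $\Psi^{\mathrm{tw}}(\tau)\bH[\![t]\!]$ \cite{CG}. Only pushforwards along proper evaluation maps occur, so noncompactness plays no role.

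Thus $\Theta=\Psi^{\mathrm{tw}}(\tau)\circ\mathsf R\jmath$. The first factor is $1$ plus negative powers of $t$, and the second involves only nonnegative powers. By (2) and induction on the Novikov degree, both $\Psi^{\mathrm{tw}}(\tau)-1$ and $\mathsf R\jmath-1$ strictly raise cohomological degree. In particular $\mathsf R\jmath=1+O(1)$.

Since $\Psi^{\mathrm{tw}}(\tau)1=1+\tau/t+O(t^{-2})$, it follows from (3) that $\tau$ has cohomological degree at least two. Each insertion of $\tau$ therefore raises total degree. At $\lambda=1$ the twisting class is $1$ plus terms of positive degree. Hence $\Psi^{\mathrm{tw}}(\tau)=\Psi_\cX+O(1)$, and the claim about $\Theta$ follows.

Finally, $P=(\mathsf R\jmath)^{-1}\mathsf R$ is a power series, and $P\equiv\iota^*\bmod h$ by (1).
\end{proof}

\begin{prop}\label{prop:rational}
The matrices of the operators $b_i\,*$ and $\mathbb S_\cX$ are rational functions of $q$.
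\end{prop}

\begin{proof}
We first show that $P$ has entries in $K[\![h,t]\!]$. Decompose $\bH_W=\jmath\bH\oplus\ker\iota^*$. Write $P=(1,\Xi)$, and let $(M_{ab})$ be the block matrix of $\omega\,*$. By \eqref{eq:intertwine}, $P$ intertwines $t\partial_\omega+\omega\,*$ with $\Theta^{-1}(t\partial_\omega+\iota^*\omega)\Theta$. In blocks this reads
\begin{equation}\label{eq:riccati}
\Xi M_{22}-M_{11}\Xi=t\,\partial_\omega\Xi+\Xi M_{21}\Xi-M_{12}.
\end{equation}

At $h=0$ and $Q=0$, the block $M_{11}$ is nilpotent. By the localization theorem, $M_{22}$ is then multiplication by $\omega$ on the cohomology of the other fixed components of the second $\Gm$. This is invertible, because the weights there are nonzero. So at $h=0$ the left side of \eqref{eq:riccati} is an invertible linear function of $\Xi$ over $K$. Since $\Xi\equiv0\bmod h$, the equation determines the coefficients of $\Xi$ in $h$ and $t$ recursively. They lie in $K$, which is stable under $\partial_\omega$.

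Put $D=\jmath b_i$. By \eqref{eq:intertwine} and Lemma \ref{lem:theta},
\[
t\partial_D+P\,(D\,*)\,\jmath=\Theta^{-1}(t\partial_D+b_i\,\cup)\,\Theta=t\partial_D+b_i*{}+O(2).
\]
Taking the part of total degree one shows that $b_i\,*$ has coefficients in $K$.

On the fixed components contained in $\cX$, the operator $\mathcal S_W$ differs from $\mathcal S_\cX$ by a single monomial $Q^{\beta_0}$ and by factors $(1+c_1(L)+jt)^{\pm1}$, which are $1+O(1)$. The same argument therefore gives
\[
P\,\mathbb S_W\,\jmath=Q^{\beta_0}\,\Theta^{-1}(1+O(1))\,\mathcal S_\cX\,\Theta=Q^{\beta_0}(1+O(1))\,\mathbb S_\cX .
\]
Taking the part of lowest total degree shows that $\mathbb S_\cX$ has coefficients in $K$. Now apply Lemma \ref{lem:rational}.
\end{proof}

\subsection{Residues}
It remains to show that $B$ is logarithmic with rational residues. Let $\alpha_1,\alpha_2$ be homogeneous integral equivariant classes on $X$. Let $N_\beta$ be the two-point genus zero invariant $\langle\alpha_1,\alpha_2\rangle_\beta$ at $h=1$.

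\begin{lem}\label{lem:gv}
There are rational numbers $n_\beta$ with a common denominator such that $\sum_{\beta\ne0}N_\beta q^\beta=-\sum_{\beta\ne0}n_\beta\log(1-q^\beta)$.
\end{lem}

\begin{proof}
We reduce to a compact target. Noether normalization gives a proper equivariant map $X\to\A^n$, where $\Gm$ acts on $\A^n$ with a single weight $e$. Put $a=\deg\alpha_1+\deg\alpha_2+1$. The class $\mathrm{ev}_1^*\alpha_1\,\mathrm{ev}_2^*\alpha_2\cap[\overline M_{0,2}(X,\beta)]^{\mathrm{vir}}$ pushes forward to $e^nN_\beta h^a$ in the equivariant cohomology of $\A^n$.

Let $A$ be an abelian variety of dimension $g\ge\max(a,3)$. Choose a $\Gm$-torsor on $A$ whose associated $\A^n$-bundle is a sum of very ample line bundles. Let $Y$ be the preimage of a general section in the associated $X$-bundle. It is smooth and projective of dimension $g$. Its first Chern class is pulled back from $A$, so it vanishes on spheres, and $Y$ is semipositive.

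All rational curves in $Y$ lie in the fibres over $A$. The virtual classes of $Y$ are obtained from those of $X$ by the Borel construction and Gysin pullback along the section. So the invariants $\langle\alpha_1,h^{g-a}\alpha_2\rangle$ of $Y$, summed over the classes mapping to $\beta$, equal $e^nN_\beta\int_Ah^g$.

By the genus zero Gopakumar--Vafa theorem for semipositive manifolds \cite[\S9]{IP}, and the comparison with algebraic invariants \cite{LT}, the two-point invariant of $Y$ in a class $\beta'$ has the form $\sum_{d\beta''=\beta'}m_{\beta''}/d$ with integers $m_{\beta''}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider a matrix coefficient $\eta=(B\alpha_1,\alpha_2)$ for the Poincar\'e pairing, which is nondegenerate on $V$. By Proposition \ref{prop:rational} it is a rational $1$-form over $\Q$. By the divisor equation and Lemma \ref{lem:gv}, its expansion is
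\[
\eta=\sum_ic_i\,d\log q_i-\sum_\beta n_\beta\,d\log(1-q^\beta),\qquad c_i\in\Q .
\]
For almost all $p$, the reduction of $\eta$ is thus closed and fixed by the Cartier operator. By Cartier's theorem it is the logarithmic differential of a rational function. So it has simple poles on $\mathbb P^m$, with residues in $\mathbb F_p$.

Hence $\eta$ has simple poles on $\mathbb P^m$, and its residues are algebraic numbers that reduce into the prime field at almost all places. They are rational by Chebotarev's theorem. Since $\mathbb P^m$ has no holomorphic $1$-forms, $B=\sum_jR_j\,d\log f_j$ with rational matrices $R_j$. In particular $E=\Q$.

The operator $\mathbb S_\cX$ is invertible by \eqref{eq:intertwine} and rational by Proposition \ref{prop:rational}. Multiply it by a Novikov monomial so that it commutes with the quantum connection, and put $t=1$ and $h=-s$. We obtain an isomorphism between $\nabla(s)$ and $\nabla(s+1)$ over $\C(s)$. It has no zeros or poles where $B$ is regular, because it is flat. So the pencil is periodic.
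\end{proof}

\end{document}
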